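\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate, url}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\Var}{Var}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\Gd}{G_{\mathrm{diag}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{prob}{Problem}
\newtheorem*{conj}{Conjecture}

\begin{document}

\title{Bi-Lipschitz rigidity of limit sets beyond the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lafont, Schmidt and van Limbeek proved that limit sets of convex cocompact surface groups in
CAT($-1$) spaces are classified up to bi-Lipschitz equivalence by their Hausdorff dimension. We
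obtain the classification for uniform lattices in all the remaining rank one groups. Two such
limit sets are bi-Lipschitz equivalent if and only if they are M\"obius equivalent, and apart from
the standard case every bi-Lipschitz map is M\"obius and virtually equivariant. We find the sharp
multiplicative constant below which a quasi-isometry must be virtually equivariant, and prove a gap
theorem for this constant. We also show that, among non-elementary hyperbolic groups, Hausdorff
dimension classifies the visual metrics only when the boundary is a circle. As an application, on a
closed negatively curved $3$-manifold two negatively curved metrics have almost-isometric universal
covers exactly when they have finite covers with the same marked length spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let a group $\Gamma$ act isometrically, properly discontinuously and convex cocompactly on a proper
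CAT($-1$) space $X$. Its limit set $\Lambda$ carries a visual metric, which is canonical up to
bi-Lipschitz equivalence. When $\Gamma$ is a surface group, Lafont, Schmidt and van Limbeek
\cite[Theorem 1.1]{LSvL} showed that $\Lambda$ is a weak quasicircle in the sense of Falconer and
Marsh \cite{FM89}. Its bi-Lipschitz class therefore remembers a single number, the Hausdorff
dimension. Surface groups are the uniform lattices of the hyperbolic plane, and our first result
gives the classification for the lattices of every other rank one symmetric space.

Let $\bH$ be a real, complex, quaternionic or octonionic hyperbolic space, with maximal curvature
$-1$. Suppose that $\Gamma$ also acts \emph{geometrically} on $\bH$, that is, isometrically,
properly and cocompactly. We call the action on $X$ \emph{round of ratio $c$} if the translation
lengths satisfy $\ell_X=c\,\ell_\bH$. A homeomorphism $\Lambda_1\to\Lambda_2$ between two limit
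sets is \emph{M\"obius} if it preserves metric cross ratios. It is a \emph{commensuration} if it
conjugates a finite index subgroup of the image of $\Gamma_1$ in $\mathrm{Homeo}(\Lambda_1)$ onto a
finite index subgroup of the image of $\Gamma_2$. A commensuration is \emph{isospectral} if this
conjugation preserves translation lengths.

\begin{thm}\label{thm:main}
For $i=1,2$, let $\Gamma_i$ act isometrically, properly discontinuously and convex cocompactly on a
proper CAT($-1$) space $X_i$, with limit set $\Lambda_i$. Assume that both groups act geometrically
on $\bH$, where $\dim\bH\geq3$. Then $\Lambda_1$ and $\Lambda_2$ are bi-Lipschitz equivalent if and
only if they are M\"obius equivalent. When they are, one of the following holds.
\begin{enumerate}
\item Both actions are round, of the same ratio.
\item Neither action is round, and {\bf every} bi-Lipschitz homeomorphism $\Lambda_1\to\Lambda_2$
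is M\"obius and is an isospectral commensuration. Moreover, the image of $\Gamma_i$ has finite
index in the group of all bi-Lipschitz homeomorphisms of $\Lambda_i$.
\end{enumerate}
\end{thm}

It suffices to assume that $\Gamma_1$ acts geometrically on $\bH$, since every group
quasi-isometric to $\bH$ does so \cite{Tu,Ch,Pa}. By geometrization, the theorem covers all closed
negatively curved $3$-manifolds. Granting the recently announced proof of Cannon's conjecture
\cite{OAI}, which we do not use, it covers all limit sets homeomorphic to $S^2$.

Our second result determines exactly how far the classification by dimension extends. For a
non-elementary hyperbolic group $\Gamma$, let $\cD(\Gamma)$ be the set of left-invariant Gromov
hyperbolic pseudometrics on $\Gamma$ that are quasi-isometric, via the identity, to a word metric.
This set contains the word metrics and the orbit metrics of the actions above. Each
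$d\in\cD(\Gamma)$ has a growth rate $h(d)$, and defines a visual quasi-metric $\rho_d$ on
$\partial\Gamma$ of Hausdorff dimension $h(d)$.

\begin{thm}\label{thm:circle}
Let $\Gamma$ be a non-elementary hyperbolic group.
\begin{enumerate}
\item If $\partial\Gamma$ is a circle, then $(\partial\Gamma,\rho_d^{\,h(d)})$ is bi-Lipschitz
equivalent to the standard circle for every $d\in\cD(\Gamma)$.
\item Otherwise there are continuum many $d\in\cD(\Gamma)$ with $h(d)=1$ for which the spaces
$(\partial\Gamma,\rho_d)$ are pairwise bi-Lipschitz inequivalent.
\end{enumerate}
\end{thm}

Part (1) is a routine extension of \cite{LSvL}; the content is in part (2).

Theorem \ref{thm:main} comes from a stronger statement about quasi-isometries. We write $(C,K)$ for
their multiplicative and additive constants, and speak of an \emph{almost-isometry} when $C=1$. If
$\Gamma$ acts geometrically on $\bH$ and $d\in\cD(\Gamma)$, set
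$$r^-(d)=\inf_\gamma\frac{\ell_d(\gamma)}{\ell_\bH(\gamma)},\qquad
r^+(d)=\sup_\gamma\frac{\ell_d(\gamma)}{\ell_\bH(\gamma)},$$
where $\gamma$ has infinite order and $\ell_d(\gamma)=\lim d(1,\gamma^n)/n$. We call $d$ round if
$r^-(d)=r^+(d)$. Orbit maps let us regard quasi-isometries $\Gamma_1\to\Gamma_2$ as quasi-isometries
of $\bH$, and conversely.

\begin{thm}\label{thm:qi}
Let $\Gamma_1,\Gamma_2$ act geometrically on $\bH$, where $\dim\bH\geq3$. Let
$d_i\in\cD(\Gamma_i)$, and put
$$C_*=\max\left\{\frac{r^+(d_1)}{r^-(d_2)},\ \frac{r^+(d_2)}{r^-(d_1)}\right\}.$$
\begin{enumerate}
\item Every $(C,K)$-quasi-isometry $(\Gamma_1,d_1)\to(\Gamma_2,d_2)$ with $C<C_*$ is at bounded
distance from an isometry of $\bH$ whose boundary map is a commensuration.
\item The constant is sharp: every isometry of $\bH$ is a $(C_*,K)$-quasi-isometry
$(\Gamma_1,d_1)\to(\Gamma_2,d_2)$ for some $K$.
\item If $C_*>1$, there is $\epsilon>0$ such that every $(C,K)$-quasi-isometry with $C<1+\epsilon$
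is an almost-isometry and induces an isospectral commensuration. These commensurations form finitely
many $(\Gamma_2,\Gamma_1)$-double cosets.
\end{enumerate}
\end{thm}

Note that $C_*\geq1$, with equality exactly when $d_1$ and $d_2$ are round of the same ratio. Let
$\mu(d_1,d_2)$ be the infimum of the multiplicative constants of all quasi-isometries. The last
problem in \cite{LSvL} asks for the value of $\mu$, and whether $\mu=1$ forces the existence of an
almost-isometry.

\begin{cor}\label{cor:mu}
In the setting of Theorem \ref{thm:qi}, $\mu(d_1,d_2)=1$ if and only if $(\Gamma_1,d_1)$ and
$(\Gamma_2,d_2)$ are almost-isometric. If there is no commensuration between the two boundaries,
then $\mu(d_1,d_2)=C_*$, and the infimum is attained.
\end{cor}

Finally we turn to Riemannian metrics. On surfaces, \cite[Theorem 1.4]{LSvL} produces families of
arbitrarily large dimension whose universal covers are almost-isometric but pairwise non-isometric.

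\begin{cor}\label{cor:riem}
Let $M$ be a closed manifold of dimension $\geq3$, homotopy equivalent to a closed negatively curved
locally symmetric manifold. Let $g_0$ be a smooth negatively curved metric on $M$. Let $\mathcal A$
be the set of smooth negatively curved metrics on $M$ whose universal cover is almost-isometric to
that of $g_0$.
\begin{enumerate}
\item A negatively curved metric $g$ lies in $\mathcal A$ if and only if $(M,g)$ and $(M,g_0)$ have
finite Riemannian covers with the same marked length spectrum, for some identification of their
fundamental groups.
\item The metrics in $\mathcal A$ have finitely many marked length spectra, and fall into countably
many isometry classes.
\item Every $g\in\mathcal A$ that is sufficiently $C^\infty$-close to $g_0$ is isometric to $g_0$.
\end{enumerate}
\end{cor}

So the families of \cite{LSvL} have no analogue on these manifolds. It is conjectured in
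\cite[Section 5]{LSvL} that every closed negatively curved manifold of dimension $\geq3$ carries two
negatively curved metrics of equal volume whose universal covers are almost-isometric and not
isometric. By (1), such a pair on any manifold as above would refute the Burns--Katok conjecture
\cite{BuK} that the marked length spectrum determines a closed negatively curved manifold. The latter
is open in dimensions $\geq3$ (see \cite{Hu}), so we do not disprove the former unconditionally.

The earlier rigidity results known to us either assume equivariance, as in Furman \cite{Fu} and
Cantrell--Reyes \cite{CR}, or compare with a symmetric model. Kar, Lafont and Schmidt \cite{KLS}
proved rigidity of almost-isometric covers when one of the two metrics is locally symmetric, either
in the quaternionic and octonionic cases or under a volume hypothesis. The entropy rigidity theorems
of Bourdon \cite{Bou} and Bonk--Kleiner \cite{BK02} also concern the symmetric model. Here both
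metrics are arbitrary, and no volume hypothesis is made. Our strategy of magnifying a boundary map at
a point of differentiability, and then using homogeneous dynamics, goes back to Mostow \cite{Mo}. It
is close in spirit to the pattern rigidity of Schwartz \cite{Sc}.

The paper is organized as follows. Section \ref{sec:back} collects the results that we quote, and
derives Theorem \ref{thm:main} and the two corollaries from Theorem \ref{thm:qi}. Parts (1) and (2)
of Theorem \ref{thm:qi} are proved in Section \ref{sec:threshold}, and part (3) in Section
\ref{sec:gap}. Section \ref{sec:circle} proves Theorem \ref{thm:circle}, and Section \ref{sec:end}
records what remains open.

\section{Background material}\label{sec:back}

\subsection{Metrics on hyperbolic groups}

We refer to \cite{BHM,CR} for the following facts. Members of $\cD(\Gamma)$ are roughly geodesic.
Quasi-isometries between them preserve quasi-centers of triangles, and distort Gromov products by at
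most a multiplicative and an additive constant. A left-invariant pseudometric quasi-isometric to a
word metric lies in $\cD(\Gamma)$ if and only if it is additive, up to bounded error, along word
geodesics. In particular $\cD(\Gamma)$ is a convex cone.

For $d\in\cD(\Gamma)$ put $\rho_d(\xi,\eta)=e^{-(\xi|\eta)}$, where the Gromov product is based at
the identity. A small power of $\rho_d$ is bi-Lipschitz equivalent to a metric, so bi-Lipschitz maps
and Hausdorff dimension make sense for $\rho_d$. By Coornaert's theorem \cite{Co,BHM}, there is a
measure on $\partial\Gamma$ for which $\rho_d$-balls of radius $r\leq1$ have measure
$\asymp r^{h(d)}$. If $d$ is the orbit metric of a convex cocompact action on a CAT($-1$) space,
then $(\partial\Gamma,\rho_d)$ is the limit set with its visual metric.

\begin{thm}[Bonk--Schramm {\cite[Theorems 6.5, 7.4, 8.2]{BS}}]\label{thm:BS}
A homeomorphism $(\partial\Gamma_1,\rho_{d_1})\to(\partial\Gamma_2,\rho_{d_2})$ is bi-Lipschitz if
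and only if it is induced by an almost-isometry $(\Gamma_1,d_1)\to(\Gamma_2,d_2)$.
\end{thm}

\begin{thm}[Cantrell--Reyes {\cite[Theorem 1.1]{CR}}]\label{thm:CR}
If $d,d'\in\cD(\Gamma)$ and $\ell_{d'}\leq C\ell_d$, then $d'\leq Cd+K$ for some $K$. In particular,
$\ell_d=\ell_{d'}$ implies that $d-d'$ is bounded \textup{(}Furman \cite{Fu}\textup{)}.
\end{thm}

In a CAT($-1$) space with visual metric $\rho$, two hyperbolic isometries $\gamma,\eta$ with four
distinct fixed points satisfy \cite{Ot,Ki}
\begin{equation}\label{eq:cross}
\lim_{n\to\infty}\big(\ell(\gamma^n\eta^n)-n\ell(\gamma)-n\ell(\eta)\big)
=2\log\frac{\rho(\gamma^-,\eta^+)\,\rho(\eta^-,\gamma^+)}{\rho(\gamma^-,\gamma^+)\,\rho(\eta^-,\eta^+)}.
\end{equation}
The pairs $(\gamma^-,\gamma^+)$ are dense in $\Lambda\times\Lambda$. So the translation lengths of
any finite index subgroup determine the cross ratio of $\Lambda$.

\subsection{Symmetric spaces and the work of Pansu}\label{sec:symm}

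We write $|xy|$ and $(\cdot|\cdot)_x$ for the distance and the Gromov product of $\bH$. Let $G$ be
the identity component of $\Isom(\bH)$. It is a simple Lie group with trivial center, and it is
transitive on unit tangent vectors. Every automorphism of its Lie algebra $\mathfrak g$ is induced
by an isometry of $\bH$.

Fix $o\in\bH$ and a group of transvections $a_t$ such that $t\mapsto a_to$ is a unit speed geodesic.
Call its backward endpoint $\infty$ and its forward endpoint $0$. Let $N<G$ be the horospherical
group fixing $\infty$, identified with $\partial\bH\setminus\{\infty\}$ by $n\mapsto n\cdot0$. An
automorphism $\theta$ of $N$ is \emph{graded} if it commutes with conjugation by the $a_t$. It is a
\emph{similarity} if it is conjugation by an isometry fixing $0$ and $\infty$. A graded automorphism
extends to the bi-Lipschitz map
$$F_\theta:\bH\to\bH,\qquad F_\theta(na_to)=\theta(n)a_to .$$
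This map has boundary values $\theta$, and satisfies $F_\theta(nx)=\theta(n)F_\theta(x)$.

\begin{thm}[Pansu {\cite[Th\'eor\`eme 5, Proposition 11.5]{Pa}}]\label{thm:Pansu}
Let $\dim\bH\geq3$, and let $\phi$ be the boundary map of a quasi-isometry of $\bH$, with
$\phi(\infty)=\infty$.
\begin{enumerate}[(i)]
\item For almost every $p\in N$, the maps $(\phi(p)a_t)^{-1}\circ\phi\circ(pa_t)$ converge locally
uniformly on $N$, as $t\to+\infty$, to a graded automorphism $\theta_p$.
\item If $\theta_p$ is a similarity for almost every $p$, then $\phi$ is the boundary map of an
isometry.
\end{enumerate}
\end{thm}

For real hyperbolic space these are the classical differentiability and Liouville theorems for
quasiconformal maps; see \cite{Mo}.

It is convenient to spread $d\in\cD(\Gamma)$ continuously over $\bH$. Choose a continuous compactly
supported $\chi\geq0$ on $\bH$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$, and set
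$$\delta(x,y)=\sum_{\gamma,\eta\in\Gamma}\chi(\gamma^{-1}x)\,\chi(\eta^{-1}y)\,d(\gamma,\eta).$$
Then $\delta\geq0$ is continuous, symmetric and $\Gamma$-invariant, and
$\delta(\gamma o,\eta o)-d(\gamma,\eta)$ is bounded. It becomes a metric after we set it to zero on
the diagonal and add a constant elsewhere. By the comparison of Gromov products and Theorem
\ref{thm:CR}, there is $\kappa$ such that
\begin{gather}
|\delta(x,y)-\delta(x',y')|\leq\kappa\,(1+|xx'|+|yy'|),\label{eq:lip}\\
|\delta(z,x)+\delta(x,y)-\delta(z,y)|\leq\kappa\,\big(1+(z|y)_x\big),\label{eq:add}\\
r^-(d)\,|xy|-\kappa\leq\delta(x,y)\leq r^+(d)\,|xy|+\kappa .\label{eq:stretch}
\end{gather}

In the setting of Theorem \ref{thm:qi} we obtain two such functions $\delta_1,\delta_2$, and we use
one $\kappa$ for both. A $(C,K)$-quasi-isometry $(\Gamma_1,d_1)\to(\Gamma_2,d_2)$ becomes a
quasi-isometry $f$ of $\bH$ which, after $K$ is enlarged, satisfies
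\begin{equation}\label{eq:qi}
C^{-1}\delta_1(x,y)-K\leq\delta_2(fx,fy)\leq C\delta_1(x,y)+K .
\end{equation}
By Selberg's lemma, the image of $\Gamma_i$ in $\Isom(\bH)$ has a torsion-free finite index subgroup
$\Delta_i<G$. An isometry $g$ is \emph{commensurating} if $\Delta_1\cap g^{-1}\Delta_2g$ is a
lattice. Its boundary map is then a commensuration. We are free to conjugate either action by an
isometry of $\bH$.

\subsection{Unipotent orbits according to Ratner and Mozes--Shah}

The group $G\times G$ acts on the right on the compact space
$\Omega=\Delta_1\backslash G\times\Delta_2\backslash G$. Let $\Gd$ be the diagonal subgroup, and for
a graded automorphism $\theta$ let $U_\theta=\{(n,\theta(n)):n\in N\}$. Both groups are generated by
unipotent one-parameter subgroups. For such a group $U$, Ratner's theorem \cite{Ra} says that the
closure of an orbit $zU$ is an orbit $zL$. Here $L\supset U$ is a closed connected subgroup in which
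the stabilizer of $z$ is a lattice.

Since $\mathfrak g$ is simple, a subalgebra of $\mathfrak g\oplus\mathfrak g$ that maps onto both
factors is either everything or the graph of an automorphism. In particular, $\Gd$ is a maximal
connected subgroup. It is its own normalizer, because $G$ has trivial center.

\begin{lem}\label{lem:ratner}
\begin{enumerate}[(i)]
\item If $\theta$ is not a similarity, every $U_\theta$-orbit is dense in $\Omega$.
\item If $\Delta_1\cap\Delta_2$ is not a lattice, the $\Gd$-orbit of $(\Delta_1,\Delta_2)$ is dense
in $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (ii) follows from Ratner's theorem and the maximality of $\Gd$.

For (i), write $\overline{zU_\theta}=zL$. The action of $N$ on $\Delta_i\backslash G$ is minimal
\cite{Ve}, so the compact set $zL$ maps onto $\Delta_i\backslash G$. Thus countably many translates
of the $i$-th projection of $L$ cover $G$, and this projection must be all of $G$.

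Suppose $L\neq G\times G$. Then $L=\{(g,\sigma g\sigma^{-1}):g\in G\}$ for an isometry $\sigma$, and
$\theta$ is conjugation by $\sigma$. As $\sigma$ normalizes $N$, it fixes $\infty$. So
$\sigma=n\sigma_0$, where $n\in N$ and $\sigma_0$ fixes $0$ and $\infty$. Now $\theta$ and
conjugation by $\sigma_0$ are graded automorphisms that agree on $N/[N,N]$. Hence they are equal,
and $\theta$ is a similarity.
\end{proof}

The next lemma is a standard consequence of the theorem of Mozes and Shah; compare \cite{EO}.

\begin{lem}\label{lem:MS}
Let $Y_n\subset\Omega$ be distinct compact $\Gd$-orbits, with invariant probability measures $m_n$.
Then $m_n$ converges weakly to the product of the Haar probability measures.
\end{lem}

\begin{proof}
By Moore's theorem, each $m_n$ is ergodic for a unipotent one-parameter subgroup of $\Gd$. Pass to a
convergent subsequence, with limit $m$. By \cite[Theorem 1.1]{MoS}, $m$ is supported on a single
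orbit $zL$ of its stabilizer $L$, and there are $s_n\in G\times G$ with $Y_n\subset zLs_n$ for large
$n$. Since $L\supset\Gd$, either $L=G\times G$ or $L=\Gd$. In the second case, comparing tangent
spaces shows that $s_n$ normalizes $\Gd$. Then $s_n\in\Gd$ and $Y_n=z\Gd$ for all large $n$, which
is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:mu} and \ref{cor:riem}}

In this subsection we assume Theorem \ref{thm:qi}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A M\"obius homeomorphism between these compact metric spaces multiplies the distance between $\xi$
and $\eta$ by $\lambda(\xi)\lambda(\eta)$, for a positive continuous function $\lambda$. So it is
bi-Lipschitz.

Conversely, let $\phi:\Lambda_1\to\Lambda_2$ be bi-Lipschitz, and let $d_i$ be the orbit metrics. If
$C_*=1$, both actions are round of the same ratio $c$. By \eqref{eq:cross}, the equivariant
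identifications $\Lambda_i\cong\partial\bH$ carry both cross ratios to the $c$-th power of the cross
ratio of $\partial\bH$. Hence $\Lambda_1$ and $\Lambda_2$ are M\"obius equivalent.

Suppose $C_*>1$. By Theorems \ref{thm:BS} and \ref{thm:qi}, $\phi$ is an isospectral commensuration
induced by an isometry of $\bH$. It is M\"obius by \eqref{eq:cross}. It also preserves $\ell_\bH$,
so $r^\pm(d_1)=r^\pm(d_2)$. As $C_*>1$, neither action is round. Now apply Theorem \ref{thm:qi}(3)
to the pair $(d_i,d_i)$. The bi-Lipschitz group of $\Lambda_i$ is a finite union of double cosets
$\Delta_ig\Delta_i$ with $g$ commensurating, and each of these is a finite union of cosets of
$\Delta_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mu}]
If $C_*=1$, the spaces are almost-isometric by Theorem \ref{thm:qi}(2). If $C_*>1$ and $\mu=1$, they
are almost-isometric by part (3). The converse is trivial, and the last assertion follows from parts
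(1) and (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:riem}]
Regard $\Gamma=\pi_1(M)$ as a lattice in $\Isom(\bH)$. When comparing two metrics, we scale both by
the same factor so that their curvatures are $\leq-1$. Part (1) follows in one direction from
Theorems \ref{thm:BS} and \ref{thm:main}, and in the other from Theorem \ref{thm:CR}.

If $g_0$ is round, all metrics in $\mathcal A$ have the same marked length spectrum. Otherwise, the
bi-Lipschitz group $L$ of the boundary of $g_0$ is a lattice in $\Isom(\bH)$ that contains $\Gamma$
with finite index. We extend $\ell_{g_0}$ to $L$ by taking powers. For each $g\in\mathcal A$ there
is $c\in\Isom(\bH)$ with
$$c\Gamma c^{-1}\subset L,\qquad \ell_g(\gamma)=\ell_{g_0}(c\gamma c^{-1})\quad(\gamma\in\Gamma).$$
Comparing covolumes gives $[L:c\Gamma c^{-1}]=[L:\Gamma]$. The group $L$ has finitely many subgroups
of this index, and $\Gamma$ has finite index in its normalizer. So only finitely many cosets
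$c\Gamma$ occur, and $\ell_g$ depends only on the coset. Thus there are finitely many marked length
spectra.

Each $\ell_g(\gamma)$ is continuous in $g$. Hence every $g_1\in\mathcal A$ has a neighborhood in
$\mathcal A$ on which the marked length spectrum is constant. By Guillarmou and Lefeuvre
\cite[Theorem 1]{GL}, a smooth metric that is sufficiently $C^\infty$-close to $g_1$ and has the
same marked length spectrum is isometric to $g_1$. This proves (3). It also completes (2), since the
$C^\infty$ topology is second countable.
\end{proof}

\section{Quasi-isometries with small constant are commensurations}\label{sec:threshold}

We prove parts (1) and (2) of Theorem \ref{thm:qi}. Part (2) is immediate from \eqref{eq:stretch}:
for any isometry $g$,
$$\frac{r^-(d_2)}{r^+(d_1)}\,\delta_1(x,y)-O(1)\leq\delta_2(gx,gy)\leq
\frac{r^+(d_2)}{r^-(d_1)}\,\delta_1(x,y)+O(1).$$

For part (1), let $f$ satisfy \eqref{eq:qi} with $C<C_*$. Given a graded automorphism $\theta$ and a
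number $K'$, let $E(\theta,K')$ be the set of points $(\Delta_1h_1,\Delta_2h_2)\in\Omega$ such that
\begin{equation}\label{eq:E}
C^{-1}\delta_1(h_1x,h_1y)-K'\leq\delta_2(h_2F_\theta x,h_2F_\theta y)\leq C\delta_1(h_1x,h_1y)+K'
\end{equation}
for all $x,y\in\bH$. This set is closed. It is $U_\theta$-invariant, because
$F_\theta(nx)=\theta(n)F_\theta(x)$. If $\theta$ is the identity, it is even $\Gd$-invariant.

\begin{lem}\label{lem:proper}
The set $E(\theta,K')$ is never all of $\Omega$.
\end{lem}

\begin{proof}
Suppose it is. Take nontrivial elements $\gamma_i\in\Delta_i$, and choose $h_i\in G$ carrying the
geodesic $t\mapsto a_to$ to the axis of $\gamma_i$. Then
$$\frac1T\,\delta_i(h_io,h_ia_To)\longrightarrow r_i:=\frac{\ell_{d_i}(\gamma_i)}{\ell_\bH(\gamma_i)}
\qquad(T\to\infty).$$
The map $F_\theta$ fixes $o$ and $a_To$, so \eqref{eq:E} gives $C^{-1}r_1\leq r_2\leq Cr_1$. The
elements $\gamma_1$ and $\gamma_2$ were chosen independently. Hence $C\geq C_*$, a contradiction.
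\end{proof}

After conjugating the action of $\Gamma_2$, we may assume that the boundary map $\phi$ of $f$ fixes
$\infty$.

\begin{lem}\label{lem:zoom}
If $\theta=\theta_p$ is a derivative of $\phi$ as in Theorem \ref{thm:Pansu}, then $E(\theta,K')$ is
nonempty for some $K'$.
\end{lem}

\begin{proof}
Put $f_t=(\phi(p)a_t)^{-1}\circ f\circ(pa_t)$. These are quasi-isometries of $\bH$ with uniform
constants, and their boundary maps converge pointwise to $\theta$. Every $x\in\bH$ is a quasi-center,
with a uniform constant, of some ideal triangle. The points $f_t(x)$ and $F_\theta(x)$ are uniform
quasi-centers of the two image triangles, and the vertices of the first converge to those of the
second. So there is $R$ with
\begin{equation}\label{eq:R}
\limsup_{t\to\infty}|f_t(x)\,F_\theta(x)|\leq R\qquad\text{for all }x\in\bH .
\end{equation}
Write $pa_t\in\Delta_1h_{1,t}$ and $\phi(p)a_t\in\Delta_2h_{2,t}$, with $h_{i,t}$ in a fixed compact
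subset of $G$. Apply \eqref{eq:qi} to the points $pa_tx$ and $pa_ty$. By the invariance of
$\delta_1$ and $\delta_2$,
$$C^{-1}\delta_1(h_{1,t}x,h_{1,t}y)-K\leq\delta_2(h_{2,t}f_tx,h_{2,t}f_ty)
\leq C\delta_1(h_{1,t}x,h_{1,t}y)+K .$$
Let $t\to\infty$ along a sequence for which $h_{i,t}\to h_i$. By \eqref{eq:lip} and \eqref{eq:R},
the pair $(h_1,h_2)$ satisfies \eqref{eq:E} with $K'=K+\kappa(1+2R)$.
\end{proof}

By the last two lemmas, $U_{\theta_p}$ has an orbit that is not dense. Lemma \ref{lem:ratner}(i)
shows that $\theta_p$ is a similarity, and this holds for almost every $p$. By Theorem
\ref{thm:Pansu}(ii), $\phi$ is the boundary map of an isometry, and $f$ is at bounded distance from
this isometry.

Conjugate the action of $\Gamma_2$ once more, so that the isometry is the identity. Then
$(\Delta_1,\Delta_2)\in E(\mathrm{id},K')$ for some $K'$. By Lemma \ref{lem:proper}, the $\Gd$-orbit
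of this point is not dense. By Lemma \ref{lem:ratner}(ii), $\Delta_1\cap\Delta_2$ is a lattice. This
proves part (1).

\section{A gap for the multiplicative constant}\label{sec:gap}

We now prove Theorem \ref{thm:qi}(3). We must rule out an infinite sequence of commensurations whose
multiplicative constants tend to $1$. The difficulty is that nothing is known about their additive
constants. The first lemma shows that these constants can be controlled on average.

For a torsion-free uniform lattice $\Delta<G$, we give the unit tangent bundle
$S(\Delta\backslash\bH)$ its Liouville probability measure. It is the image of the Haar measure of
$\Delta\backslash G$. We write $\varphi_t$ for the geodesic flow, and $t\mapsto v(t)$ for the
geodesic in $\bH$ determined by a lift of $v$. A $\Delta$-invariant function $\Phi$ on
$\bH\times\bH$ defines functions $\Phi_T(v)=\Phi(v(0),v(T))$ on $S(\Delta\backslash\bH)$.

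\subsection{A uniform lower bound on average}

The auxiliary function $u$ below is modeled on the sub-actions of ergodic optimization.

\begin{lem}\label{lem:well}
For each $\kappa$ there is $A=A(\kappa,\bH)$ with the following property. Let $\Delta<G$ be a
torsion-free uniform lattice. Let $\Phi:\bH\times\bH\to\mathbb R$ be continuous, symmetric,
$\Delta$-invariant and bounded below, and suppose that it satisfies \eqref{eq:add} with constant
$\kappa$. Then
$$\|\max(-\Phi_T,0)\|_2\leq A\qquad\text{for all }T>0 .$$
\end{lem}

\begin{proof}
Let $u(x)=\inf_z\Phi(z,x)$, which is finite. Choose a Borel $\Delta$-equivariant map $x\mapsto z_x$
with $\Phi(z_x,x)\leq u(x)+1$. To do so, select $z_x$ from a countable dense set for $x$ in a Borel
fundamental domain, and extend equivariantly. By \eqref{eq:add},
$$u(y)\leq\Phi(z_x,y)\leq u(x)+1+\Phi(x,y)+\kappa\big(1+(z_x|y)_x\big).$$
Exchange $x$ and $y$, and add the two inequalities. The terms in $u$ cancel, and we get
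\begin{equation}\label{eq:well}
-2\Phi(x,y)\leq2+\kappa\big(2+(z_x|y)_x+(z_y|x)_y\big).
\end{equation}

If $\psi$ is the angle at $x$ between $z$ and $y$, comparison with the hyperbolic law of cosines
gives $\cosh|zy|\geq\cosh(|zx|+|xy|)\sin^2(\psi/2)$. Hence
$$0\leq(z|y)_x\leq1-\log\sin(\psi/2).$$
Now take $x=v(0)$ and $y=v(T)$. Given $x$, the point $z_x$ is fixed, while $v$ is uniformly
distributed on the unit sphere at $x$. The function $\log\sin(\psi/2)$ is square integrable on that
sphere. So the $L^2$-norm of $(z_x|y)_x$ is bounded in terms of $\bH$ alone. The same bound holds
for $(z_y|x)_y$, because $v\mapsto-\varphi_Tv$ preserves the measure and exchanges $x$ and $y$. The
lemma follows from \eqref{eq:well}.
\end{proof}

\subsection{Bounded variance forces roundness}

The next lemma is a coarse version of the familiar fact that a H\"older function of zero asymptotic
variance is cohomologous to a constant. We include a proof, because $\delta$ is only additive up to
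bounded error.

\begin{lem}\label{lem:var}
Let $d,\delta,\Delta$ be as in Section \ref{sec:symm}. If $\sup_{T>0}\Var(\delta_T)<\infty$, then
$d$ is round.
\end{lem}

\begin{proof}
By \eqref{eq:add} we have $|\delta_{s+t}-\delta_s-\delta_t\circ\varphi_s|\leq\kappa$ for
$s,t\geq0$. So the mean of $\delta_t$ is additive in $t$ up to an error $\kappa$. It is also
continuous in $t$, and therefore stays within $\kappa$ of $ct$ for some $c$. The functions
$B_t=\delta_t-ct$ are bounded in $L^2$, and
\begin{equation}\label{eq:cocycle}
|B_{s+t}-B_s-B_t\circ\varphi_s|\leq\kappa .
\end{equation}
It suffices to show that they are uniformly bounded.

Let $U$ be a weak $L^2$ limit of a subsequence of the averages $\frac1k\int_0^kB_t\,dt$. For fixed
$s$, we have $\frac1k\int_0^k(B_{s+t}-B_t)\,dt\to0$ in $L^2$. Averaging \eqref{eq:cocycle} over $t$
therefore gives, for each $s\geq0$,
\begin{equation}\label{eq:cob}
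|U-U\circ\varphi_s-B_s|\leq\kappa\qquad\text{almost everywhere.}
\end{equation}
By Mazur's lemma, some sequence of convex combinations of the averages converges to $U$ almost
everywhere. Define $U$ at every point as the upper limit of this sequence, allowing the values
$\pm\infty$, and lift it to $S\bH$. Suppose $v$ and $v'$ have the same forward endpoint, and their
base points are within distance $r$. Then $|v(t)v'(t)|\leq r$ for all $t\geq0$, so \eqref{eq:lip}
gives
\begin{equation}\label{eq:stable}
U(v)\leq U(v')+\kappa(1+2r).
\end{equation}

By the symmetry of $\delta$, we have $B_s(-\varphi_sv)=B_s(v)$. Apply \eqref{eq:cob} at $v$ and at
$-\varphi_sv$, and subtract. This shows that $V(v)=U(v)+U(-v)$ satisfies
$|V-V\circ\varphi_s|\leq2\kappa$ almost everywhere, for each $s\geq0$. The geodesic flow is ergodic.
Averaging over $s$ and using the mean ergodic theorem, we find that $V$ is essentially bounded.

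For $\xi\in\partial\bH$, let $\widehat U(\xi)$ be the value of $U$ on the unit vector at $o$ that
points to $\xi$. In the coordinates given by the two endpoints and time, Liouville measure is
equivalent to a product measure. So by \eqref{eq:stable}, the sum $\widehat U(\xi)+\widehat U(\eta)$
is essentially bounded on the set of pairs whose geodesic meets the open unit ball about $o$. This
set contains a product neighborhood of each antipodal pair. By Fubini's theorem, $\widehat U$ is
essentially bounded near each point of $\partial\bH$, and hence on all of $\partial\bH$.

Applying \eqref{eq:stable} over a compact fundamental domain, we see that $U$ is essentially bounded.
By \eqref{eq:cob}, the continuous functions $B_s$ are uniformly bounded.
\end{proof}

\subsection{Finitely many commensurations}

Assume that $C_*>1$. For a commensurating isometry $g$, let $C(g)$ be the infimum of the numbers
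$C\geq1$ for which $f=g$ satisfies \eqref{eq:qi} with some $K$. This number depends only on the
double coset $\Delta_2g\Delta_1$. If both metrics are round, then $C(g)=C_*$ for all $g$. In that
case part (1) shows that there is no quasi-isometry with $C<C_*$, and we are done. So assume that at
least one of the metrics is not round.

\begin{lem}\label{lem:finite}
For some $\epsilon>0$, only finitely many double cosets of commensurating isometries have
$C(g)<1+\epsilon$.
\end{lem}

\begin{proof}
Otherwise there are commensurating isometries $g_n$, in distinct double cosets, that satisfy
\eqref{eq:qi} with constants $(C_n,K_n)$, where $C_n\leq2$ and $C_n\to1$. After passing to a
subsequence and conjugating the action of $\Gamma_2$, we may assume $g_n\in G$. The orbits
$Y_n=(\Delta_1,\Delta_2g_n)\Gd$ are compact and distinct. With
$\Delta^n=\Delta_1\cap g_n^{-1}\Delta_2g_n$, we have $Y_n\cong\Delta^n\backslash G$.

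Put $\delta_2^n(x,y)=\delta_2(g_nx,g_ny)$. The two functions
$$\Phi=C_n\delta_1-\delta_2^n,\qquad\Phi'=C_n\delta_2^n-\delta_1$$
are continuous, symmetric, $\Delta^n$-invariant and bounded below. They satisfy \eqref{eq:add} with
constant $3\kappa$. Moreover
$$|\delta_1-\delta_2^n|\leq\max(-\Phi,0)+\max(-\Phi',0)+(C_n-1)(\delta_1+\delta_2^n).$$
For $T>0$, consider the continuous function on $\Omega$ given by
$$J_T(\Delta_1h_1,\Delta_2h_2)=\delta_1(h_1o,h_1a_To)-\delta_2(h_2o,h_2a_To).$$
Lemma \ref{lem:well} and \eqref{eq:stretch} give
$$\|J_T\|_{L^2(m_n)}\leq2A+(C_n-1)\,O(1+T),$$
where $A=A(3\kappa,\bH)$ is independent of $n$ and $T$.

Fix $T$ and let $n\to\infty$. By Lemma \ref{lem:MS}, we get $\|J_T\|_2\leq2A$ for the product
measure. For that measure the two terms of $J_T$ are independent. Therefore
$$\Var\big((\delta_1)_T\big)+\Var\big((\delta_2)_T\big)\leq4A^2\qquad\text{for all }T>0 .$$
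By Lemma \ref{lem:var} both metrics are round, contrary to our assumption.
\end{proof}

Decrease $\epsilon$ so that $1+\epsilon<C_*$, and so that $C(g)<1+\epsilon$ implies $C(g)=1$. By
part (1), a $(C,K)$-quasi-isometry with $C<1+\epsilon$ is at bounded distance from a commensurating
isometry $g$. Then $C(g)=1$, and $g$ lies in one of finitely many double cosets. The equality
$C(g)=1$ implies that $g$ preserves translation lengths on $\Delta_1\cap g^{-1}\Delta_2g$. Theorem
\ref{thm:CR}, applied to this lattice, shows that $g$ is an almost-isometry. This completes the proof
of Theorem \ref{thm:qi}.

\section{Only circles are classified by dimension}\label{sec:circle}

This section proves Theorem \ref{thm:circle}. We treat in turn circle boundaries, the other groups
that are not virtually free, and virtually free groups.

\subsection{Circle boundaries}

We use the standard parametrization by measure; compare \cite{FM89,HM}. Let $\rho$ be a metric that
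is bi-Lipschitz equivalent to a power $\rho_d^{\,\tau}$, and let $Q=h(d)/\tau$. Let $\nu$ be a
measure for which $\rho$-balls of radius $r\leq1$ have measure $\asymp r^Q$. By \cite{BK05}, the
boundary of a one-ended hyperbolic group is linearly connected, and this property is invariant under
quasisymmetries. So there is $L$ such that any $\xi,\eta$ lie in a connected set of diameter at most
$L\rho(\xi,\eta)$.

Let $\sigma(\xi,\eta)$ be the smaller of the measures of the two arcs joining $\xi$ to $\eta$. Then
$(\partial\Gamma,\sigma)$ is isometric to a standard circle. Put $r=\rho(\xi,\eta)$. One of the two
arcs has diameter at most $Lr$, so $\sigma(\xi,\eta)\lesssim r^Q$.

Each of the two arcs $I$ contains a point $\zeta$ with $\rho(\zeta,\xi)=r/2$, and then
$\rho(\zeta,\eta)\geq r/2$. Every point of the open ball $B(\zeta,r/2L)$ is joined to $\zeta$ by a
connected set that misses $\xi$ and $\eta$. So this ball lies in $I$, and $\nu(I)\gtrsim r^Q$. Thus
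$\sigma\asymp\rho^Q\asymp\rho_d^{\,h(d)}$, which proves part (1).

\subsection{Groups that are not virtually free}

Assume that $\Gamma$ is not virtually free and that $\partial\Gamma$ is not a circle. Fix a finite
generating set $S$, with word metric $d_S$.

\begin{lem}\label{lem:transverse}
There are a nondegenerate continuum $Z\subset\partial\Gamma$ and an element $w\in\Gamma$ of infinite
order with the following property. For each $R$, the intersections of the geodesic rays from $1$ to
$Z$ with the $R$-neighborhoods of the cosets $g\langle w\rangle$ have uniformly bounded diameter.
\end{lem}

\begin{proof}
Suppose $\Gamma$ has more than one end. By accessibility \cite{Du}, it splits nontrivially over
finite subgroups, with a one-ended quasiconvex vertex group $V$. Take $Z=\partial V$, and let $w$
act hyperbolically on the Bass--Serre tree. The orbit map to the tree is Lipschitz. It is uniformly
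bounded on the rays to $Z$, and it is a uniform quasi-isometric embedding on the cosets
$g\langle w\rangle$. This gives the claim.

Suppose $\Gamma$ is one-ended. We first find $w$ whose fixed points are not local cut points of
$\partial\Gamma$. If there are no local cut points, any $w$ of infinite order will do. Otherwise,
since $\partial\Gamma$ is not a circle, Bowditch \cite{Bow} provides an action of $\Gamma$ on a tree
without a global fixed point. Its vertex stabilizers are quasiconvex, and their limit sets contain
all the local cut points. Choose $w$ hyperbolic on this tree. No nontrivial power of $w$ lies in a
vertex stabilizer, so the fixed points of $w$ avoid these limit sets.

The group $\Gamma$ is hyperbolic relative to the maximal two-ended subgroup $P$ containing $w$. The
two-point set $\partial P$ does not locally disconnect $\partial\Gamma$. Under these hypotheses, a
theorem of Mackay and Sisto \cite[Theorem 1.3]{MaS} (with $\mathcal P_1=\emptyset$ and
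$\mathcal P_2=\{P\}$) gives a quasi-isometric embedding $\mathbb H^2\to\Gamma$ that is transversal.
This means that, for each $R$, its image meets the $R$-neighborhoods of the cosets of $P$ in sets of
uniformly bounded diameter. Let $Z$ be its boundary circle. The rays from $1$ to $Z$ stay uniformly
close to the image, and the claim follows.
\end{proof}

For $d\in\cD(\Gamma)$, let $\alpha(d)$ be the infimum of the Hausdorff dimensions of the
nondegenerate continua in $(\partial\Gamma,\rho_d)$. It is positive, since a power of $\rho_d$ is
equivalent to a metric. The ratio $\alpha(d)/h(d)$ is a bi-Lipschitz invariant, and it does not
change when $d$ is scaled. We show that it can be arbitrarily small.

After replacing $w$ by a power, choose $u$ such that $u$ and $w$ freely generate a free group.
Enlarge $S$ so that it contains $u$. Let $d_m$ be the word metric of $S\cup\{w^k:|k|\leq m\}$. The
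$m^n$ elements $uw^{k_1}\cdots uw^{k_n}$ with $1\leq k_j\leq m$ are distinct, and have length at
most $2n$. Hence $h(d_m)\geq\frac12\log m$.

Let $\pi$ be a nearest point projection, for $d_S$, onto a geodesic ray from $1$ to $Z$. If $\pi(x)$
and $\pi(y)$ are far apart, then the geodesic $[x,y]$ passes uniformly close to both. The cosets
$g\langle w\rangle$ are uniformly quasiconvex. So by Lemma \ref{lem:transverse} there is $D$,
independent of $m$ and of the ray, such that $d_m(x,y)=1$ implies $d_S(\pi(x),\pi(y))\leq D$.
Therefore $d_m(1,x)\geq d_S(1,x)/D$ for all $x$ on the ray.

Given $\xi,\eta\in Z$, apply this to a quasi-center of $(1,\xi,\eta)$ on the ray to $\xi$. We get
$\rho_{d_m}\leq C_m\,\rho_{d_S}^{1/D}$ on $Z$. Consequently
$$\alpha(d_m)\leq\Hdim(Z,\rho_{d_m})\leq D\,h(d_S),\qquad\text{and so}\qquad
\frac{\alpha(d_m)}{h(d_m)}\longrightarrow0 .$$

Fix $m$ with $\alpha(d_m)/h(d_m)<\alpha(d_S)/h(d_S)$, and consider the metrics $(1-t)d_S+td_m$ for
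$0\leq t\leq1$. For nearby values of $t$, their Gromov products agree up to a bounded error and a
factor close to $1$. So the Hausdorff dimensions of all subsets agree up to that factor. Hence
$\alpha/h$ is continuous in $t$, and takes an interval of values. Scaling these metrics to have
$h=1$ proves part (2) in this case.

\subsection{Virtually free groups}

Here we adapt the martingale argument that Falconer and Marsh \cite{FM92} used for self-similar
Cantor sets. Let $\Gamma$ act geometrically on a locally finite simplicial tree $\cT$ without leaves,
with base vertex $o$. Choose hyperbolic elements $\gamma_1,\gamma_2$ whose axes are not translates
of each other. Only finitely many translates of the axis of $\gamma_2$ pass through a given vertex.
So for some $k$, the axis of $\gamma_1$ contains a segment $I$ of length $k$ that lies in no such
translate.

Let $\mathcal P$ be the finite set of $\Gamma$-orbits of oriented segments of length $k$. A
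\emph{weight} is a function $\omega:\mathcal P\to(0,\infty)$ that is invariant under reversal of
orientation. Let $W_\omega(x,y)$ be the sum of $\omega$ over the subsegments of length $k$ of
$[x,y]$. This is additive along geodesics up to bounded error. After a constant is added off the
diagonal, it defines $d_\omega\in\cD(\Gamma)$ on the orbit of $o$. Write $\ell_\omega$ and
$\rho_\omega$ for its translation length and visual quasi-metric. Increasing the weight of $I$ and
of its reverse increases $\ell_\omega(\gamma_1)$, and leaves $\ell_\omega(\gamma_2)$ unchanged. So
the ratio $\ell_\omega(\gamma_1)/\ell_\omega(\gamma_2)$ takes an interval of values.

For $p,q\in\mathcal P$, let $n_{pq}$ be the number of ways to extend a segment of class $p$ forward
by one edge so that its last $k$ edges have class $q$. The matrix $(n_{pq})$ is irreducible. Indeed,
given two oriented segments, choose a hyperbolic element whose attracting point is ahead of the first
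and whose repelling point is behind the second. A large power of it moves the second segment to a
position following the first on a common geodesic.

Scale $\omega$ so that the matrix $(n_{pq}e^{-\omega(q)})$ has spectral radius $1$, and let $v$ be a
positive right eigenvector. For a vertex $x$ at distance at least $k$ from $o$, let $p(x)$ be the
class of the last $k$ edges of $[o,x]$. Let $[x]\subset\partial\cT$ be the cylinder of rays from $o$
that pass through $x$. The formula
$$\nu_\omega[x]=v(p(x))\,e^{-W_\omega(o,x)}$$
defines a measure on $\partial\cT$. If $x'$ is a child of $x$, with $p=p(x)$ and $q=p(x')$, then
$$\frac{\nu_\omega[x']}{\nu_\omega[x]}=P_\omega(p,q):=e^{-\omega(q)}\,\frac{v(q)}{v(p)}.$$
Branch points occur with bounded gaps along every ray, so
$\nu_\omega[x]\asymp\diam_{\rho_\omega}[x]$. In particular $h(d_\omega)=1$. Let $\mathbb F_\omega$
be the countable field generated by the numbers $P_\omega(p,q)$.

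\begin{lem}
Let $\omega,\omega'$ be weights scaled as above. If there is a bi-Lipschitz homeomorphism
$f:(\partial\cT,\rho_{\omega'})\to(\partial\cT,\rho_\omega)$, then
$e^{-\ell_{\omega'}(\gamma)}\in\mathbb F_\omega$ for every hyperbolic $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
Let $A=[x]$ be a small cylinder, and let $A'=[x']$ for a child $x'$ of $x$. Both sets have diameter
$\asymp\diam A$, and lie at distance $\gtrsim\diam A$ from their complements. The same is then true
of $f(A)$ and $f(A')$. Let $[y]$ be the smallest cylinder containing $f(A)$. There is $j$,
independent of $x$, such that $f(A)$ and $f(A')$ are unions of cylinders $j$ levels below $y$.

It follows that $\nu_\omega(f(A))\asymp\nu_{\omega'}(A)$. It also follows that
$\nu_\omega(f(A'))/\nu_\omega(f(A))$ lies in a finite subset of $\mathbb F_\omega$ that is
independent of $x$.

Let $\xi_n$ be the $n$-th vertex on the ray to $\xi$. The functions
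$$R_n(\xi)=\frac{\nu_\omega(f[\xi_n])}{\nu_{\omega'}[\xi_n]}$$
form a martingale for $\nu_{\omega'}$, and are bounded away from $0$ and $\infty$. So
$R_{n+1}/R_n\to1$ almost everywhere. This quotient takes only finitely many values, and hence equals
$1$ for all large $n$. For such $n$,
$$P_{\omega'}\big(p(\xi_n),p(\xi_{n+1})\big)
=\frac{\nu_\omega(f[\xi_{n+1}])}{\nu_\omega(f[\xi_n])}\in\mathbb F_\omega .$$
Under $\nu_{\omega'}$, the sequence $p(\xi_n)$ is an irreducible finite Markov chain. Almost surely
it makes each allowed transition infinitely often. Thus $P_{\omega'}(p,q)\in\mathbb F_\omega$
whenever $n_{pq}>0$. The product of these numbers over one period of the axis of $\gamma$ is
$e^{-\ell_{\omega'}(\gamma)}$.
\end{proof}

By the lemma, the ratio $\ell_\omega(\gamma_1)/\ell_\omega(\gamma_2)$ takes only countably many
values on each bi-Lipschitz class. Since it takes an interval of values in total, there are continuum
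many classes. This completes the proof of Theorem \ref{thm:circle}.

\section{Concluding remarks}\label{sec:end}

Theorem \ref{thm:main} places no restriction on the CAT($-1$) spaces, but it does restrict the
groups. We use the symmetric space to differentiate the boundary map and to apply Ratner's theorem.
We have no substitute for these steps on, for example, the Gromov--Thurston manifolds. We expect the
following statement, and we have proved it only when the fundamental groups are rank one lattices.
This includes all of dimension $3$.

\begin{conj}
Let $M_1$ and $M_2$ be closed manifolds of dimension $\geq3$ and curvature $\leq-1$. If their
universal covers are almost-isometric, then the boundaries at infinity are M\"obius equivalent.
\end{conj}

The metrics constructed for Theorem \ref{thm:circle}(2) are Gromov hyperbolic, and we do not claim
that they come from CAT($-1$) spaces. For the manifolds of Corollary \ref{cor:riem}, part (3) of
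that corollary shows that dimension already fails to classify among negatively curved Riemannian
metrics. We do not know this for a general negatively curved manifold.

Finally, Theorem \ref{thm:qi} shows that $\mu(d_1,d_2)$ is the smaller of $C_*$ and the infimum of
$C(g)$ over the commensurating isometries $g$. For non-arithmetic lattices there are only finitely
many double cosets of such $g$, by Margulis's commensurator theorem. So in that case the infimum is
attained, by Theorem \ref{thm:CR}.

\begin{prob}
Is $\mu(d_1,d_2)$ always attained when $\Gamma_1$ and $\Gamma_2$ are commensurable arithmetic
lattices?
\end{prob}

\begin{thebibliography}{LSvL}

\bibitem[BHM]{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic measures versus
quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[BK02]{BK02} M. Bonk and B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions},
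J. Differential Geom. 61 (2002).

\bibitem[BK05]{BK05} M. Bonk and B. Kleiner, \emph{Quasi-hyperbolic planes in hyperbolic groups},
Proc. Amer. Math. Soc. 133 (2005).

\bibitem[BS]{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces},
Geom. Funct. Anal. 10 (2000).

\bibitem[Bou]{Bou} M. Bourdon, \emph{Sur le birapport au bord des CAT($-1$)-espaces},
Publ. Math. IH\'ES 83 (1996).

\bibitem[Bow]{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups},
Acta Math. 180 (1998).

\bibitem[BuK]{BuK} K. Burns and A. Katok, \emph{Manifolds with non-positive curvature},
Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[CR]{CR} S. Cantrell and E. Reyes, \emph{Manhattan geodesics and the boundary of the space
of metric structures on hyperbolic groups}, arXiv:2210.07136.

\bibitem[Ch]{Ch} R. Chow, \emph{Groups quasi-isometric to complex hyperbolic space},
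Trans. Amer. Math. Soc. 348 (1996).

\bibitem[Co]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace
hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[Du]{Du} M. Dunwoody, \emph{The accessibility of finitely presented groups},
Invent. Math. 81 (1985).

\bibitem[EO]{EO} A. Eskin and H. Oh, \emph{Ergodic theoretic proof of equidistribution of Hecke
points}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[FM89]{FM89} K. Falconer and D. Marsh, \emph{Classification of quasi-circles by Hausdorff
dimension}, Nonlinearity 2 (1989).

\bibitem[FM92]{FM92} K. Falconer and D. Marsh, \emph{On the Lipschitz equivalence of Cantor sets},
Mathematika 39 (1992).

\bibitem[Fu]{Fu} A. Furman, \emph{Coarse-geometric perspective on negatively curved manifolds and
groups}, in Rigidity in Dynamics and Geometry, Springer, 2002.

\bibitem[GL]{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov
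manifolds}, Ann. of Math. 190 (2019).

\bibitem[HM]{HM} D. Herron and V. Mayer, \emph{Bi-Lipschitz group actions and homogeneous Jordan
curves}, Illinois J. Math. 43 (1999).

\bibitem[Hu]{Hu} T. Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces},
arXiv:2609.29188.

\bibitem[KLS]{KLS} A. Kar, J.-F. Lafont and B. Schmidt, \emph{Rigidity of almost-isometric universal
covers}, arXiv:1409.3064.

\bibitem[Ki]{Ki} I. Kim, \emph{Marked length rigidity of rank one symmetric spaces and their
product}, Topology 40 (2001).

\bibitem[LSvL]{LSvL} J.-F. Lafont, B. Schmidt and W. van Limbeek, \emph{Quasicircle boundaries and
exotic almost-isometries}, arXiv:1409.8607.

\bibitem[MaS]{MaS} J. Mackay and A. Sisto, \emph{Quasi-hyperbolic planes in relatively hyperbolic
groups}, arXiv:1111.2499.

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Quasi-conformal mappings in $n$-space and the rigidity of
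hyperbolic space forms}, Publ. Math. IH\'ES 34 (1968).

\bibitem[MoS]{MoS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of
unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[OAI]{OAI} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, September 2026,
\url{github.com/openai/math}.

\bibitem[Ot]{Ot} J.-P. Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques
d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992).

\bibitem[Pa]{Pa} P. Pansu, \emph{M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des
espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of
unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sc]{Sc} R. Schwartz, \emph{Symmetric patterns of geodesics and automorphisms of surface
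groups}, Invent. Math. 128 (1997).

\bibitem[Tu]{Tu} P. Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986).

\bibitem[Ve]{Ve} W. Veech, \emph{Unique ergodicity of horospherical flows}, Amer. J. Math. 99 (1977).

\end{thebibliography}

\end{document}
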